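\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\HL}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

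\title{Sharp $L^p$ theory for higher-order fractional Dirichlet problems on Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Dirichlet problem for $(-\Delta)^s$ with prescribed trace $u/\dist^{s-1}=g\in L^p(\partial\Omega)$, for every noninteger $s>0$ and every bounded Lipschitz domain $\Omega\subset\R^N$. The solution satisfies a nontangential maximal estimate and is represented by Green, Poisson, and Martin kernels. For $s>1$ and $4\le N\le\max\{7,2s+2\}$, the largest exponent that works in all Lipschitz domains is $\max\{\frac{2(N-1)}{N-3},\frac{2s}{s-1}\}$. A maximum principle of Agmon--Miranda type holds in all Lipschitz domains if and only if $N\le3$ or $s<1$.
\end{abstract}

\section{Introduction}

A basic question in potential theory is how much regularity a domain needs for solutions to be recovered from their boundary values by an integral formula. For the Laplacian, Dahlberg \cite{D77} showed that Lipschitz regularity suffices for data in $L^2$. In this work we study the same question for all noninteger powers $(-\Delta)^s$, with emphasis on the higher-order case $s>1$.

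Throughout, $N\ge2$, $s\in(0,\infty)\setminus\N$, $\Omega\subset\R^N$ is a bounded open set with Lipschitz boundary, and $d(x):=\dist(x,\R^N\setminus\Omega)$. The operator $(-\Delta)^s$ has symbol $|\xi|^{2s}$ and acts, in the sense of distributions, on
\[
\cL^1_s:=L^1\big(\R^N,(1+|x|)^{-N-2s}dx\big).
\]
We consider the problem
\begin{equation}\label{DP}
(-\Delta)^su=f\ \text{ in }\Omega,\qquad u=h\ \text{ in }\R^N\setminus\Omega,\qquad \frac{u}{d^{s-1}}=g\ \text{ on }\partial\Omega .
\end{equation}
In the unit ball, the Green function is given by Boggio's formula
\begin{equation}\label{boggio}
G_s(x,y)=k_{N,s}|x-y|^{2s-N}\int_0^{\rho(x,y)}\frac{t^{s-1}\,dt}{(1+t)^{N/2}},\qquad
\rho(x,y)=\frac{(1-|x|^2)(1-|y|^2)}{|x-y|^2},
\end{equation}
where $k_{N,s}=2^{1-2s}/(\omega_N\Gamma(s)^2)$ and $\omega_N=|\partial B_1|$. Starting from it, Abatangelo, Jarohs, and Salda\~na \cite{AJS} solved \eqref{DP} in balls by explicit kernels for all $s>0$, and also prescribed traces of lower order. In smooth domains, \eqref{DP} is covered by the pseudodifferential theory of Grubb \cite{G15}.

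Results for rough domains are of two kinds. If $s\in(0,1)$, one can use the maximum principle. Problem \eqref{DP} is then solved in $C^{1,1}$ domains in \cite{A15}, and an abstract Martin representation holds in Lipschitz domains \cite{B99}. Recently, Colombo, Fern\'andez-Real, and Ros-Oton \cite{CFR} proved square estimates for the Green function on surfaces parallel to a Lipschitz boundary, and used them to solve the problem with \emph{exterior} data in a weighted $L^2$ space.

If the order is an integer $m\ge2$, one can use locality instead. The $L^2$ theory on Lipschitz domains is due to Dahlberg, Kenig, and Verchota \cite{DKV}, Verchota \cite{V90}, and Pipher and Verchota \cite{PV95}. The Agmon--Miranda maximum principle holds for $N\le 3$ and fails for $N\ge4$ \cite{PV92,PV95b}. Shen \cite{S06a,S06b} proved solvability for $2\le p\le\frac{2(N-1)}{N-3}$, and found the sharp range of $p$ for $N\le 2m+2$, and for $N\le7$ if $m=2$.

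For noninteger $s>1$ the operator is nonlocal and the maximum principle fails in general \cite{AJSa}. To our knowledge, the solvability of \eqref{DP} in Lipschitz domains has not been established in the literature in this case. We work with the following notion of solution. Fix a large aperture $\alpha_0$, depending on $\Omega$, and set
\[
\cN_\beta u(z):=\sup\big\{d(x)^{-\beta}|u(x)|\ :\ x\in\Omega,\ |x-z|<\alpha_0\, d(x)\big\},\qquad z\in\partial\Omega .
\]

\begin{defi}
Let $f\in L^\infty(\Omega)$, $g\in L^p(\partial\Omega)$, and let $h\in\cL^1_s$ vanish in a neighborhood of $\overline\Omega$. A function $u\in\cL^1_s\cap C(\Omega)$ is an \emph{$L^p$-solution} of \eqref{DP} if the first two equations hold, $\cN_{s-1}u\in L^p(\partial\Omega)$, and $u/d^{s-1}\to g$ nontangentially a.e.\ on $\partial\Omega$.
\end{defi}

Let $G_s$ now denote the Green function of $\Omega$. The Poisson and Martin kernels are
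\begin{equation}\label{kernels}
\Gamma_s(x,y):=-(-\Delta)^s_yG_s(x,y)\quad(y\notin\overline\Omega),\qquad
M_s(x,z):=\lim_{y\to z}\frac{G_s(x,y)}{d(y)^s}\quad(z\in\partial\Omega).
\end{equation}
The limit is nontangential, and it exists by Theorem \ref{green:thm} below. For $N\ge4$ and $s>1$ let
\[
p_*:=\max\Big\{\frac{2(N-1)}{N-3},\ \frac{2s}{s-1}\Big\}.
\]
The maximum is attained by the first number if and only if $2s\ge N-1$.

\begin{thm}[Well-posedness and integral representation]\label{main:thm}
There is $\eps>0$, depending only on $N$, $s$, and the Lipschitz constant of $\Omega$, with the following property. Let $p>2-\eps$ satisfy
\begin{enumerate}
\item[(a)] $p\le\infty$, if $N\le3$ or $s<1$;
\item[(b)] $p<p_*+\eps$, if $s>1$ and $4\le N\le\max\{7,2s+2\}$;
\item[(c)] $p<\frac{2(N-1)}{N-3}+\eps$, in the remaining cases.
\end{enumerate}
Then, for all $f,g,h$ as above, \eqref{DP} has a unique $L^p$-solution $u$. It satisfies
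\begin{equation}\label{main:est}
\|\cN_{s-1}u\|_{L^p(\partial\Omega)}\le C\big(\|g\|_{L^p(\partial\Omega)}+\|f-(-\Delta)^sh\|_{L^\infty(\Omega)}\big)
\end{equation}
with $C=C(\Omega,s,p)$ and, for $x\in\Omega$,
\begin{equation}\label{rep}
u(x)=\int_\Omega G_s(x,y)f(y)\,dy+\int_{\R^N\setminus\overline\Omega}\Gamma_s(x,y)h(y)\,dy+\Gamma(s)\Gamma(s+1)\int_{\partial\Omega}M_s(x,z)g(z)\,dz .
\end{equation}
Moreover, every $u\in\cL^1_s\cap C(\Omega)$ with $\cN_{s-1}u\in L^p(\partial\Omega)$ that satisfies the first two equations in \eqref{DP} is an $L^p$-solution for some $g$.
\end{thm}

The exponents cannot be improved in cases (a) and (b).

\begin{thm}[Sharpness]\label{sharp:thm}
\begin{enumerate}
\item[(i)] Let $N\ge4$, $s>1$, and $p>p_*$. There are a bounded Lipschitz domain and $f\in L^\infty$ such that \eqref{DP} with $g=0$ and $h=0$ has no $L^p$-solution.
\item[(ii)] Let $2s\ge N-1$ and $1<p<2$. There is a bounded Lipschitz domain in which \eqref{DP} with zero data has a nontrivial $L^p$-solution.
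\end{enumerate}
\end{thm}

For $2s\ge N-1$ the examples are complements of thin cones, as in the polyharmonic case \cite{KMR,PV92,PV95b}. For $2s<N-1$ we use a family of thin cones whose tips form a Cantor set of dimension close to $N-1-2s$. The case $p=\infty$ of the two theorems settles when a substitute for the maximum principle is available.

\begin{cor}[Agmon--Miranda maximum principle]\label{AM}
If $N\le3$ or $s<1$, then the $L^2$-solution of \eqref{DP} with $h=0$ satisfies
\[
|u|\le C(\Omega,s)\big(\|g\|_{L^\infty(\partial\Omega)}+\|f\|_{L^\infty(\Omega)}\big)\,d^{s-1}\qquad\text{in }\Omega .
\]
For every $N\ge4$ and $s>1$ this estimate fails in some bounded Lipschitz domain.
\end{cor}

Theorem \ref{main:thm} is proved together with its dual statement, which is an analogue of Dahlberg's theorem.

\begin{thm}[Green potentials]\label{green:thm}
There is $q>2$ such that, for $f\in L^\infty(\Omega)$, the function $v=\int_\Omega G_s(\cdot,y)f(y)\,dy$ satisfies $\|\cN_sv\|_{L^q(\partial\Omega)}\le C\|f\|_{L^\infty(\Omega)}$, and $v/d^s$ has nontangential limits a.e. For each $x\in\Omega$, the limit in \eqref{kernels} exists for a.e.\ $z$, and $M_s(x,\cdot)\in L^q(\partial\Omega)$.
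\end{thm}

The proofs use no layer potentials. The translation method of Savar\'e \cite{Sav} (see \cite{BN} for $s<1$) bounds $v/d^s$ in $L^2$ on each parallel surface, and the difficulty is to take the supremum over all scales. We do this by induction on the order. For $s<1$ we construct a barrier from the fact that the $s$-th power of a nonnegative subharmonic function is $s$-subharmonic. By duality and a summation over the scales at which $\partial\Omega$ is not flat, the estimate for Green potentials implies the estimate for the Dirichlet problem of the same order. Finally, $\Delta v$ solves a Dirichlet problem of order $s-1$, which closes the induction. An induction on the order is used for integer powers in \cite{V90}. The idea of deducing the range of $p$ from the boundary decay of local solutions, and of improving it by Maz'ya's weighted inequalities \cite{M99}, is due to Shen \cite{S06a,S06b}.

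\begin{remark}
Two questions are left open. For $N\ge8$ and $1<s<\frac N2-1$, we do not decide solvability between $\frac{2(N-1)}{N-3}$ and $p_*$. Secondly, we prescribe only the trace of highest order. If $s=m+\sigma$ with $m\in\N$ and $\sigma\in(0,1)$, then Theorem \ref{main:thm} also yields the more singular $s$-harmonic functions $\sum_{k=0}^m\int_{\partial\Omega}M_{k+\sigma}(\cdot,z)g_k(z)\,dz$, which appear in balls in \cite{AJS}. We do not characterize this larger class.
\end{remark}

The paper is organized as follows. Section \ref{sec:prelim} contains local estimates. In Section \ref{sec:max} we prove the maximal estimates, and in Section \ref{sec:rep} we deduce Theorems \ref{main:thm} and \ref{green:thm}. Theorem \ref{sharp:thm} is shown in Section \ref{sec:ex}. The appendix is devoted to the boundedness of local solutions.

\subsection{Notations}

We write $n:=N-1$, $L:=(-\Delta)^s$, $B_r:=B_r(0)$, $\cE(u,v):=\langle Lu,v\rangle$, and $\cE(u):=\cE(u,u)$. For a bounded open set $U$, let $\cH^s_0(U)$ be the closure of $C_c^\infty(U)$ in $H^s(\R^N)$, and let $G_Uf\in\cH^s_0(U)$ be the weak solution of $Lv=f$ in $U$.

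The letter $D$ denotes an epigraph $\{x_N>\psi(x')\}$ with $\psi(0)=0$ and $\operatorname{Lip}\psi\le\mu$. When working in $D$, we let $d$ be the distance to $\R^N\setminus D$, and constants may depend on $N$, $s$, $\mu$, and the exponents and cutoff functions involved. On $\partial D$ or $\partial\Omega$, we denote by $dz$ the surface measure, by $\nu$ the outer normal, by $\Sigma_r(z)$ the part of the boundary in $B_r(z)$, and by $\HL$ the Hardy--Littlewood maximal operator. We put $\Sigma_r:=\Sigma_r(0)$. For $u\in\cL^1_s$ let
\[
T(u;z,r):=\int_{\R^N}\frac{r^{2s}\,|u(x)|\,dx}{(r+|x-z|)^{N+2s}},\qquad T_\beta:=r^{-\beta}T,\qquad \cM_\beta u(z):=\sup_{0<r\le1}T_\beta(u;z,r).
\]
For a function $g$ on the boundary let
\begin{equation}\label{Lambda}
\Lambda_tg(x):=\int\frac{t^s\,g(z)\,dz}{(t+|x-z|)^{N+2s}},\qquad\text{so that}\qquad\int_{\R^N}|w|\,\Lambda_tg\,dx=\int g\;T_s(w;\cdot,t)\,dz .
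\end{equation}
Finally, $\zeta_t$ is a smooth function with $0\le\zeta_t\le1$, $\zeta_t=0$ on $\{d\le t\}$, $\zeta_t=1$ on $\{d\ge2t\}$, and $|\nabla^j\zeta_t|\le C_jt^{-j}$.

\section{Preliminary results}\label{sec:prelim}

\subsection{Maximal functions}

We have
\begin{equation}\label{dyadic}
T(u;z,r)\approx\sum_{j\ge0}4^{-sj}\fint_{B_{2^jr}(z)}|u|,\qquad
\cM_\beta u(z)\approx T(u;z,1)+\sup_{r\le1}r^{-\beta}\fint_{B_r(z)}|u|\quad(\beta<2s).
\end{equation}
The quantity $T(u;z,r)$ changes by a bounded factor if $z$ moves by $O(r)$ or if $r$ is doubled.

Up to a smoothing convolution, $L$ is an elliptic pseudodifferential operator of order $2s$. Its kernel off the diagonal is a multiple of $|x-y|^{-N-2s}$. Hence, if $\chi\in C_c^\infty(\R^N)$, then $L(\chi u)-Lu$ is smooth in the interior of $\{\chi=1\}$, with local bounds in terms of $T(u;0,1)$. We use this tacitly when cutting off. It also gives the interior estimate
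\begin{equation}\label{interior}
\|u\|_{C^\alpha(B_{1/2})}\le C\big(T(u;0,1)+\|Lu\|_{L^\infty(B_1)}\big)\qquad\text{for }\alpha<2s,
\end{equation}
which holds for all $\alpha$ if $Lu=0$ in $B_1$.

Let $-1<\beta<2s$. If $u\in L^1(\R^N)$ vanishes outside $\Omega$, then
\begin{equation}\label{NM}
\cN_\beta u\le C\big(\cM_\beta u+\|Lu\|_{L^\infty(\Omega)}\big),\qquad \cM_\beta u\le C\,\HL(\cN_\beta u).
\end{equation}
The first bound is \eqref{interior}, rescaled. For the second, note that $|u(x)|\le d(x)^\beta\cN_\beta u$ on a surface ball of radius $\approx d(x)$. By Fubini's theorem, $\int_{B_r(z)}|u|\le Cr^{\beta+1}\int_{\Sigma_{Cr}(z)}\cN_\beta u$.

If $w$ vanishes outside $D$, then
\begin{equation}\label{young}
\int_{\{r<d\le2r\}}w^2\le r^{2\beta+1}\ \text{ for all }r>0\qquad\Longrightarrow\qquad\sup_{t>0}\|T_\beta(w;\cdot,t)\|_{L^2(\partial D)}\le C .
\end{equation}
Indeed, by Young's inequality in $x'$, the layer $\{r<d\le 2r\}$ contributes at most $Ct^{2s}r^{\beta+1}(t+r)^{-1-2s}$ to $\|T(w;\cdot,t)\|_{L^2}$. The sum over dyadic $r$ is at most $Ct^\beta$.

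\begin{lemma}\label{comm:lem}
Let $u\in L^1(\R^N)$ vanish outside $D$, let $x\in D$, and assume that $|Lu|\le F$ in $D\cap B_t(x)$. Then
\[
\big|L(\zeta_tu)-\zeta_tLu\big|(x)\le C\Lambda_tg(x)+CF\,1_{\{d\le4t\}}(x),\qquad g:=T_{s-1}(u;\cdot,t).
\]
The same holds in $\Omega$ for small $t$.
\end{lemma}

\begin{proof}
By scaling, let $t=1$. If $d(x)\le4$, the left side is at most $C(T(u;x,1)+F)$. For $d(x)<\frac12$ this follows from the form of the kernel. For $\frac12\le d(x)\le4$ we use in addition \eqref{interior}, since $[L,\zeta_1]$ has order $2s-1$. Moreover, $T(u;x,1)\le C\Lambda_1g(x)$.

If $d(x)>4$, the left side is at most $C\int_{\{d<2\}}|u(y)||x-y|^{-N-2s}dy$. This is bounded by $C\Lambda_1g(x)$, because each $y\in D$ with $d(y)<2$ lies in $B_3(z)$ for all $z$ in a subset of $\partial D$ of measure at least $c$.
\end{proof}

\subsection{Local solutions}

For a ball $B$, let $\cS(B)$ be the set of all $v\in\cL^1_s\cap H^s_{loc}(B)$ that vanish a.e.\ in $B\setminus D$. For $v\in\cS(B_2)$ put
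\[
[v]:=T(v;0,1)+\|Lv\|_{L^\infty(D\cap B_2)} .
\]
We state local results with hypotheses in $B_2$ and conclusions in $B_1$. By scaling and covering, they hold for any pair of concentric balls. A compactly supported $H^s$ function that vanishes outside $D$ can be approximated in $C_c^\infty(D)$ by translating upwards and mollifying, so it is an admissible test function.

\begin{lemma}\label{rellich}
Let $v\in\cS(B_2)$ with $[v]\le1$ and let $\chi\in C_c^\infty(B_2)$.
\begin{enumerate}
\item[(i)] $\|\chi v\|_{H^s}\le C$, with $C$ independent of $\mu$.
\item[(ii)] Assume that $s>1$, or that $Lv=f$ in $D\cap B_2$ with $\|f\|_{C^1(B_2)}\le1$. Then, for $0<t\le1$,
\[
\|\chi v\|_{H^{s+1/4}}\le C,\qquad\int_{\{d<t\}}(\chi v)^2\le Ct^{2s+1},\qquad\|T_s(v;\cdot,t)\|_{L^2(\Sigma_1)}\le C .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) After cutting off, we may assume that $v\in H^s$ has compact support and that $|Lv|\le F$ in $D\cap B_{R}$, where $R<2$ and $\supp\chi\subset B_R$. For $r<r'\le R$ choose $\chi_1,\chi_2\in C_c^\infty(B_{r'})$ with $\chi_1=1$ on $B_r$ and $\chi_2=1$ near $\supp\chi_1$. Then
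\[
\cE(\chi_1v)=\int_D\chi_1^2v\,Lv+\langle[L,\chi_1]v,\chi_1v\rangle,\qquad
\|[L,\chi_1]v\|_{H^{-s}}\le C\,\frac{\|\chi_2v\|_{H^{s-1}}+\|v\|_{H^{-k}}}{(r'-r)^{A}}
\]
for any $k\ge1$ and some $A=A(N,s,k)$. Interpolating $H^{s-1}$ between $H^s$ and $H^{-k}$, we get
\[
\|v\|_{H^s(B_r)}\le\tfrac12\|v\|_{H^s(B_{r'})}+C(r'-r)^{-A'}\big(\|v\|_{H^{-k}}+F\big).
\]
The standard iteration lemma gives
\begin{equation}\label{cacc}
\|\chi v\|_{H^s}\le C_k\big(\|v\|_{H^{-k}}+F\big).
\end{equation}
Since $L^1\subset H^{-N}$, this proves (i).

(ii) Let $w=\chi v$ and let $f$ agree with $Lv$ in $D\cap B_2$. Then $Lw=\chi f+[L,\chi]v$ in $D$, and the right side is bounded in $H^{1-s}(\R^N)$ by (i). If $y_N\ge\mu|y'|$, then $w_y:=w(\cdot-y)$ vanishes outside $D$. Since $\cE(w_y)=\cE(w)$,
\[
\cE(w-w_y)=2\cE(w,w-w_y)\le C\|w-w_y\|_{H^{s-1}}\le C|y| .
\]
Averaging over such $y$ with $|y|\le1/R$ gives $\int_{|\xi|>R}|\xi|^{2s}|\widehat w|^2\le C/R$. This proves the first estimate. It also shows that a difference of $w$ of order $k>s+\frac12$ and step $t$ has $L^2$ norm at most $Ct^{s+1/2}$. On $\{0<x_N-\psi(x')<t\}$ we have $w(x)=\sum_{j=0}^k(-1)^j\binom kjw(x-jte_N)$, which gives the second estimate. The third follows from \eqref{young}.
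\end{proof}

\begin{lemma}\label{half}
Let $D=\{x_N>0\}$.
\begin{enumerate}
\item[(i)] Let $v\in\cS(B_2)$ and $Lv=f$ in $D\cap B_2$, with $T(v;0,1)+\|f\|_{C^{N+2}(B_2)}\le1$. Then $\fint_{B_r(z)}(|v|+|\nabla_{x'}v|)\le Cr^s$ for $z\in\Sigma_1$ and $r\le\frac12$.
\item[(ii)] Let $V\in\cS(B_R)$ and $T_s(V;0,R)\le1$ for all $R\ge1$. If $LV=0$ in $D$, then $V=c\,(x_N)_+^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cut off $v$, mollify it in $x'$, and apply \eqref{cacc} to its tangential derivatives. It follows that the tangential derivatives of $v$ of order at most $N+1$ are locally bounded in $H^s$. Lemma \ref{rellich}(ii) therefore applies to them, after cutting off. The Sobolev inequality in $x'$ gives $\int_0^t(|v|^2+|\nabla_{x'}v|^2)\,dx_N\le Ct^{2s+1}$ for $|x'|\le\frac32$ and $t\le\frac12$, and (i) follows.

(ii) Applying (i) to $V_R:=R^{-s}V(R\,\cdot)$, we get $\fint_{B_r}|\nabla_{x'}V|\le Cr^s/R$ for $R\ge2r$. So $V$ depends only on $x_N$, and it solves the same problem on the line. Let $\chi\in C_c^\infty(-2,2)$ equal $1$ near $0$. By \eqref{interior}, $\chi V_R=G_{(0,2)}F_R$ with $|F_R|\le C$. Formula \eqref{boggio} holds also in dimension one. It shows that the Green function of $(0,2)$ satisfies
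\[
\frac{G_s(t,y)}{\varrho(t)^s}=k_{1,s}\,\varrho(y)^s\int_0^1\frac{\tau^{s-1}\,d\tau}{(\varrho(t)\varrho(y)\tau+|t-y|^2)^{1/2}},\qquad\varrho(t):=t(2-t).
\]
This is at most $Cy^{s-1}$ for $y>2t$, and its integral over $y<2t$ is $O(t^s)$. Hence it converges in $L^1(0,2)$ as $t\to0$. Thus $V(Rt)/(Rt)^s$ converges as $t\to0$, uniformly in $R\ge1$, and the limit $c$ does not depend on $R$. Taking $t=x_N/R$ and $R\to\infty$ gives the claim.
\end{proof}

The next lemma is proved in the appendix.

\begin{lemma}\label{bounded}
Assume that
\begin{equation}\label{Hb}
2s<N\qquad\text{and}\qquad\big(\,s<1\ \text{ or }\ N\le\max\{7,2s+2\}\,\big).
\end{equation}
Then $\|v\|_{L^\infty(B_1)}\le C[v]$ for all $v\in\cS(B_2)$.
\end{lemma}

We also recall how $L$ acts on homogeneous functions. If $Y_\ell$ is a spherical harmonic of degree $\ell$ and $-N<\Re\gamma<2s$, then $L(|x|^\gamma Y_\ell)=\lambda_\ell(\gamma)|x|^{\gamma-2s}Y_\ell$ in $\R^N\setminus\{0\}$, where
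\begin{equation}\label{mellin}
\lambda_\ell(\gamma)=4^s\,\frac{\Gamma\big(\frac{\ell+N+\gamma}2\big)\,\Gamma\big(\frac{\ell+2s-\gamma}2\big)}{\Gamma\big(\frac{\ell-\gamma}2\big)\,\Gamma\big(\frac{\ell+N+\gamma-2s}2\big)} .
\end{equation}
This follows from Bochner's formula for the Fourier transform of $|x|^\gamma Y_\ell$.

\section{Maximal estimates}\label{sec:max}

In this section we prove the following local result by induction on the integer part of $s$.

\begin{thm}\label{local:thm}
There is $q=q(N,s,\mu)>2$ such that $\|\cM_sv\|_{L^q(\Sigma_1)}\le C[v]$ for all $v\in\cS(B_2)$.
\end{thm}

\begin{lemma}\label{gehring}
For a given $s$, it suffices to prove this estimate with $q=2$ for all $D$.
\end{lemma}

\begin{proof}
Let $k:=\cM_sv+[v]$, $z\in\Sigma_{3/2}$, and $r\le\frac14$. The estimate with $q=2$, rescaled to $B_{2r}(z)$, gives
\[
\fint_{\Sigma_r(z)}\sup_{\rho\le r}T_s(v;\cdot,\rho)^2\le C\big(T_s(v;z,r)+[v]\big)^2\le C\inf_{\Sigma_r(z)}k^2 .
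\]
For $r\le\rho\le1$ we have $T_s(v;\cdot,\rho)\le C\inf_{\Sigma_r(z)}k$ on $\Sigma_r(z)$. Hence $\fint_{\Sigma_r(z)}k^2\le C\inf_{\Sigma_r(z)}k^2$. So $k^2$ is locally an $A_1$ weight, and it satisfies a reverse H\"older inequality.
\end{proof}

\subsection{Orders below one}

In this subsection $0<s<1$.

\begin{lemma}\label{power}
Let $H\ge0$ be continuous and subharmonic in $\R^N$, with $H(x)\le C(1+|x|)$. Then $(-\Delta)^s(H^s)\le0$ in every open set where $H$ is smooth and positive.
\end{lemma}

\begin{proof}
Write the fundamental solution of $-\Delta$ as $\Phi(|x|^2)$. Since $\Phi'(t)=-t^{-N/2}/(2\omega_N)$, the function $\Phi$ is convex. For $y>0$ let
\[
P_y(x):=-\Delta_x\big[\Phi(|x|^2+y^2)\big]=\frac{N}{\omega_N}\frac{y^2}{(|x|^2+y^2)^{N/2+1}},\qquad\rho(x,y):=P_y*H(x).
\]
The function $P_y$ is a radial probability density, so $\rho(x,y)\ge H(x)$. Moreover, $\Delta_{x,y}\rho=\rho_y/y$.

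Fix $(x,y)$ and $b\in\R^N$. Let $X:=b\cdot\nabla_x+\frac{|b|^2-y^2}{2y}\partial_y$, $t_0(z):=|z-x|^2+y^2$, and $t_1(z):=|z-x-b|^2$. Then $t_1-t_0=Xt_0$. The function
\[
\Psi:=\Phi(t_1)-\Phi(t_0)-\Phi'(t_0)(t_1-t_0)
\]
is nonnegative and satisfies $\Delta_z\Psi=-\delta_{x+b}+(1+X)P_y(x-z)$. Also $\Psi=O(|z|^{-N})$ and $\nabla\Psi=O(|z|^{-N-1})$ at infinity, so we may integrate by parts:
\[
0\le\int\Psi\,d(\Delta H)=-H(x+b)+\rho+X\rho\le\rho+b\cdot\nabla_x\rho+\frac{|b|^2-y^2}{2y}\rho_y .
\]
This quadratic polynomial in $b$ is nonnegative, so its discriminant gives $|\nabla_{x,y}\rho|^2\le2\rho\rho_y/y$. Therefore
\[
\Big(\Delta_{x,y}+\frac{1-2s}y\partial_y\Big)\rho^s=s(1-s)\rho^{s-2}\Big(\frac{2\rho\rho_y}y-|\nabla_{x,y}\rho|^2\Big)\ge0 .
\]
Let $V$ and $W$ be the Caffarelli--Silvestre extensions \cite{CS} of $H^s$ and $|x|^{3s/2}$. At infinity $\rho^s=o(W)$. The maximum principle gives $\rho^s\le V+\eps W$ for every $\eps>0$, so $V(x,y)\ge H(x)^s$. The claim follows from $(-\Delta)^s(H^s)(x)=-c\lim_{y\to0}y^{-2s}(V(x,y)-H(x)^s)$, where $c>0$.
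\end{proof}

\begin{proof}[Proof of Theorem \ref{local:thm} for $s<1$]
Let $\tau_D:=G_{D\cap B_2}1\ge0$.

\emph{Step 1: comparison.} Let $v$ vanish in $B_2\setminus D$, with $T(v;0,1)\le1$, $|v|\le1$ in $B_{7/4}$, and $Lv\le1$ in $D\cap B_2$. Assume that $v\in H^s_{loc}(B_2)$, or that $v$ is continuous in $\R^N$ and smooth in $D\cap B_2$. We claim that
\begin{equation}\label{compare}
v\le C\tau_D\qquad\text{in }B_1 .
\end{equation}
Take cutoffs $\chi\in C_c^\infty(B_{7/4})$ with $\chi=1$ on $B_{3/2}$, and $\varphi\in C_c^\infty(\R^N\setminus \overline{B_1})$ with $\varphi=1$ on $B_2\setminus B_{5/4}$. For large $C$, the function $w=\chi v-\varphi-C\tau_D$ satisfies $w\le0$ outside $D\cap B_{5/4}$ and $Lw\le0$ in $D\cap B_{4/3}$. In the first case $w\le0$ by the weak maximum principle. In the second case $w$ is upper semicontinuous, and we would have $Lw>0$ at a positive maximum. This proves \eqref{compare}.

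\emph{Step 2: a barrier.} Let $H$ be the harmonic replacement of $(|x|-3)_+$ in $D\cap B_4$. It is continuous and subharmonic in $\R^N$, it vanishes in $B_3\setminus D$, and $H(e_N)\approx1$. By Lemma \ref{power} and \eqref{compare}, $H^s\le C\tau_D$ in $B_1$. Put $k_t(z):=H(z+te_N)/t$. Dahlberg's theorem \cite{D77} gives $\int_{\Sigma_{1/2}}k_t\ge c$ and $\int_{\Sigma_{1/2}}k_t^2\le C$ for $0<t\le1$. By H\"older's inequality, $\int_{\Sigma_{1/2}}k_t^s\ge c$. Harnack's inequality for $H$ now yields
\begin{equation}\label{lower}
\int_{\Sigma_1}T_s(\tau_D;\cdot,t)\,dz\ge c\qquad\text{for }0<t\le1 .
\end{equation}

\emph{Step 3: conclusion.} Let $w\in H^s(\R^N)$, $w\ge0$, and $Lw\ge0$ in $D\cap B_8$. Fix a cutoff $\varphi$ supported in a small ball around $4e_N$. By the weak Harnack inequality \cite[Section 3.3]{FR}, $w\ge c\,T(w;0,1)$ on this ball. Hence $L((1-\varphi)w)\ge c\,T(w;0,1)$ in $D\cap B_2$, and so $w\ge c\,T(w;0,1)\,\tau_D$. By \eqref{lower}, $T(w;0,1)\le C\int_{\Sigma_1}T_s(w;\cdot,t)$.

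We apply this to the rescalings $w=\tau_D(z+r\,\cdot)$ in the epigraphs $(D-z)/r$ and obtain
\[
T_s(\tau_D;z,r)\le C\fint_{\Sigma_r(z)}T_s(\tau_D;\cdot,t)\qquad\text{for }z\in\Sigma_1,\ 0<t\le r\le\tfrac18 .
\]
By Lemma \ref{rellich}(ii), $T_s(\tau_D;\cdot,t)$ is bounded in $L^2(\Sigma_{3/2})$. The maximal theorem and the limit $t\to0$ give $\|\cM_s\tau_D\|_{L^2(\Sigma_1)}\le C$. For $v\in\cS(B_2)$, Lemma \ref{bounded} and \eqref{compare} show that $|v|\le C[v]\tau_D$ in $B_1$. We conclude by covering and by Lemma \ref{gehring}.
\end{proof}

\subsection{Sources close to the boundary}

In this subsection $s$ is any order for which Theorem \ref{local:thm} holds, and $q'$ is the conjugate exponent of $q$. We call $p\in(q',\infty]$ \emph{admissible} if
\begin{equation}\label{adm}
\frac1p>\frac1q-\frac1n,\qquad\text{or if \eqref{Hb} holds and}\quad\frac{sq}p>s-1 .
\end{equation}
Since $q>2$, the exponent $2$ is admissible. For small $\eps$, so are all exponents in Theorem \ref{main:thm}. The source $\Lambda_tg$ in the next result plays the role of a boundary datum $g$ placed at distance $t$ from $\partial D$.

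\begin{prop}\label{source}
Let $p$ be admissible, $0\le g\in L^p(\partial D)$, $F\ge0$, and $0<t\le1$. If $u\in\cS(B_2)$ and $|Lu|\le F+\Lambda_tg$ in $D\cap B_2$, then
\[
\|\cM_{s-1}u\|_{L^p(\Sigma_1)}\le C\big(\|g\|_{L^p}+F+T(u;0,1)\big),
\]
where $C$ does not depend on $t$.
\end{prop}

\begin{proof}
\emph{Step 1: decay.} Let $v\in\cS(B_2)$ with $Lv=0$ in $D\cap B_2$ and $T(v;0,1)\le1$, and let $0<\eta\le1$. By Theorem \ref{local:thm}, $T_{s-1}(v;\cdot,\eta)$ is at most $C\eta$ in $L^q(\Sigma_{3/2})$. It is essentially constant at scale $\eta$, so it is at most $C\eta^{1-n/q}$ on $\Sigma_1$. Under \eqref{Hb} it is also at most $C\eta^{1-s}$, by Lemma \ref{bounded}. H\"older's inequality and \eqref{adm} give $\theta>0$ such that
\begin{equation}\label{decay}
\|T_{s-1}(v;\cdot,\eta)\|_{L^p(\Sigma_1)}\le C\eta^\theta .
\end{equation}
Moreover, for each $\eta$ there is $\delta>0$ such that, with $C$ independent of $\eta$,
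\begin{equation}\label{flat}
T_{s-1}(v;\cdot,\eta)\le C\eta\ \text{ on }\Sigma_1,\quad\text{if $\psi$ is within $\delta$ of an affine function on }\{|x'|<2\}.
\end{equation}
To see this, take solutions $v_j$ with $\delta_j\to0$ and a cutoff $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_{7/4}$. By Lemma \ref{rellich}(i), a subsequence of $\chi v_j$ converges in $L^1$ and weakly in $H^s$. In $B_{3/2}$, the limit $w$ solves a problem in a half-space with a smooth right side whose norms are under control. Lemma \ref{half}(i) gives $T(w;\cdot,\eta)\le C\eta^s$ on the limiting hyperplane in $\overline{B_1}$. Since $T((1-\chi)v_j;\cdot,\eta)\le C\eta^{2s}$ in $B_1$, \eqref{flat} follows.

\emph{Step 2: splitting.} Let $b:=F+\HL(g^{q'})^{1/q'}$. Let $z\in\partial D$ and $B_{2r}(z)\subset B_2$, and put $U:=D\cap B_{4r}(z)$ and $u_1:=G_U(1_{B_{2r}(z)}Lu)$. We claim that
\begin{equation}\label{split}
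\|u_1\|_{L^1}\le Cr^{N+s-1}b(z).
\end{equation}
Replacing $u$ by $r^{1-s}u(z+r\,\cdot)$ and $t$ by $t/r$, we may assume that $z=0$ and $r=1$, with $t>0$ arbitrary. Let $|\phi|\le1$ and $w:=G_U\phi$. Then $\|w\|_{L^1}\le C$ and $\|T_s(w;\cdot,t)\|_{L^q(\Sigma_3)}\le C$. The latter is Theorem \ref{local:thm} for $t\le1$ and is trivial for $t\ge1$. The part of $g$ outside $\Sigma_3$ contributes at most $C\,\HL g(0)$ to $\Lambda_tg$ in $B_2$. Hence, by \eqref{Lambda},
\[
\int u_1\phi=\int_{D\cap B_2}w\,Lu\le C\big(F+\HL g(0)\big)+\int_{\Sigma_3}g\;T_s(w;\cdot,t)\le Cb(0),
\]
which proves \eqref{split}.

\emph{Step 3: summation.} Identify $\partial D$ with $\R^n$ by projection. Fix a small cube $Q_0$ meeting $\Sigma_1$ and let $\eta=2^{-j_0}$, with $j_0$ to be chosen. Subdivide $Q_0$ repeatedly, so that a cube $Q$ of side $\ell(Q)$ has children $Q'$ of side $\eta\ell(Q)$. Set $K:=\sqrt n\,(1+\mu)$ and
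\[
a_Q:=\sup_{z\in Q}T_{s-1}(u;z,K\ell(Q)),\qquad b_Q:=\inf_Qb .
\]
Call $Q$ \emph{flat} if $Q\ne Q_0$ and $\psi$ is within $\delta\ell(Q)$ of an affine function on $5KQ$. Call the other cubes \emph{bad}.

For $z\in Q$ and $r=K\ell(Q)$, Step 1 applies to $u-u_1$ in $B_{2r}(z)$, while $u_1$ is controlled by \eqref{split}. Given $\eps_0>0$, we can therefore choose first $\eta$ and then $\delta$ such that
\begin{align}
\sum_{Q'}a_{Q'}^p|Q'|&\le(\eps_0a_Q^p+Cb_Q^p)|Q|&&\text{for every }Q,\label{step:all}\\
a_{Q'}&\le\tfrac12a_Q+Cb_Q&&\text{for every child $Q'$ of a flat }Q.\label{step:flat}
\end{align}
If $p=\infty$, then \eqref{decay} gives \eqref{step:flat} for all cubes, and the proposition follows by iteration. So let $p<\infty$.

By the weak geometric lemma for Lipschitz graphs \cite{Dor,DS}, the bad subcubes of any cube $R$ have total measure at most $C|R|$. Applied to the maximal cubes $R$ with $b_R>\lambda$, for each $\lambda>0$, this gives
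\begin{equation}\label{carleson}
\sum_{Q\text{ bad}}b_Q^p|Q|\le C\int_{Q_0}b^p .
\end{equation}
For $Q\ne Q_0$, consider the smallest bad cube strictly containing $Q$, and let $Q^\circ$ be its child containing $Q$. All cubes $R$ with $Q\subsetneq R\subset Q^\circ$ are flat and satisfy $b_R\le b_Q$. Iterating \eqref{step:flat}, we get
\begin{equation}\label{chain}
a_Q\le a_{Q^\circ}+Cb_Q .
\end{equation}
Let $S$ be the sum of $a_Q^p|Q|$ over the bad cubes of the first $k$ generations, and let $S'$ be the same sum over their children. Distinct bad cubes with the same $Q^\circ$ are disjoint. Hence \eqref{chain}, \eqref{carleson}, and \eqref{step:all} give
\[
S\le a_{Q_0}^p|Q_0|+2^pS'+C\int_{Q_0}b^p,\qquad S'\le\eps_0S+C\int_{Q_0}b^p .
\]
With $\eps_0=2^{-p-1}$ we obtain $S'\le C(a_{Q_0}^p+\int_{Q_0}b^p)$, uniformly in $k$. By \eqref{chain}, the same bound holds for $\int_{Q_0}\sup_{Q\ni z}a_Q^p\,dz$. Since $p>q'$, we have $\|b\|_{L^p(Q_0)}\le C(F+\|g\|_{L^p})$. Covering $\Sigma_1$ by cubes $Q_0$ ends the proof.
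\end{proof}

\subsection{The induction step}

\begin{proof}[Proof of Theorem \ref{local:thm} for $s>1$]
Assume that the theorem holds for the order $s-1$. We mark with a prime the objects $L$, $T$, $\cM$, $\Lambda$ of that order. Let $[v]\le1$ and $V:=\chi v$, where $\chi\in C_c^\infty(B_2)$ equals $1$ on $B_{7/4}$. Since $2s>2$, \eqref{interior} and Lemma \ref{rellich}(ii) give
\[
\int_{\{t<d\le2t\}}|\nabla^jV|^2\le Ct^{2(s-j)+1}\qquad\text{for }j=0,1,2\text{ and }t>0 .
\]
In particular, $\nabla^2V\in L^1(D)$ and $\|\Delta(\zeta_tV)-\zeta_t\Delta V\|_{L^1}\le Ct^{s-1}\to0$. So the distribution $w:=-\Delta V$ is an integrable function that vanishes outside $D$. It satisfies $|L'w|=|LV|\le C$ in $D\cap B_{3/2}$.

By \eqref{young} with $\beta=s-2$, the functions $g_t:=T'_{s-2}(w;\cdot,t)$ are bounded in $L^2(\partial D)$. By Lemma \ref{comm:lem},
\[
|L'(\zeta_tw)|\le C+C\Lambda'_tg_t\qquad\text{in }D\cap B_{5/4},\quad\text{for }t<\tfrac14,
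\]
and $\zeta_tw\in H^{s-1}_{loc}(B_{3/2})$ by interior regularity. Proposition \ref{source} with $p=2$ and Fatou's lemma give
\begin{equation}\label{lap}
\|\cM'_{s-2}w\|_{L^2(\Sigma_1)}\le C .
\end{equation}

It remains to pass from $\Delta V$ to $V$. Let $B^*$ be the ball of radius $1/(1+\mu)$ around $-e_N$. Every $W\in L^1(B_2)$ that vanishes in $B^*$ satisfies
\[
\fint_{B_1}|W|\le2^{-s-1}\fint_{B_2}|W|+C\fint_{B_2}|\Delta W| .
\]
Otherwise, a sequence with $\fint_{B_2}|W_j|=1$ and $\Delta W_j\to0$ in $L^1$ would converge in $L^1_{loc}(B_2)$ to a nonzero harmonic function vanishing in $B^*$. We apply this to $W=V(z+r\,\cdot)$ with $z\in\partial D$. For $A(r):=r^{-s}\fint_{B_r(z)}|V|$ we get
\[
A(r)\le\tfrac12A(2r)+C\cM'_{s-2}w(z)\qquad\text{for }r\le1 .
\]
Hence $\cM_sV\le C(1+\cM'_{s-2}w)$. The theorem follows from \eqref{lap} and Lemma \ref{gehring}.
\end{proof}

\section{Boundary traces and representation formulas}\label{sec:rep}

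We now work in $\Omega$ and write $G:=G_\Omega$. Constants may depend on $\Omega$. Covering $\partial\Omega$ by balls of a small radius $r$, we deduce from Theorem \ref{local:thm} that
\begin{equation}\label{G1}
\|\cM_sGf\|_{L^q(\partial\Omega)}\le C_r\|Gf\|_{L^1}+Cr^s\|f\|_{L^\infty}.
\end{equation}
In particular, the left side is at most $C\|f\|_{L^\infty}$. By \eqref{Lambda} and duality, $\|G\Lambda_tg\|_{L^1}\le C\|g\|_{L^{q'}}$. Proposition \ref{source} then gives, for admissible $p$ and $0<t\le1$,
\begin{equation}\label{G2}
\|\cM_{s-1}G(f+\Lambda_tg)\|_{L^p(\partial\Omega)}\le C\big(\|f\|_{L^\infty}+\|g\|_{L^p}\big).
\end{equation}
We also use the Poincar\'e inequality
\begin{equation}\label{poincare}
\|w\|_{L^2(B_R(z))}^2\le CR^{2s}\cE(w)\qquad\text{for }w\in\cH^s_0(\Omega),\ z\in\partial\Omega,\ R>0 .
\end{equation}
It holds for every $w\in H^s$ after subtracting a polynomial of degree less than $s$. The polynomial can be dropped because $w$ vanishes on a ball of radius $cR$ in $B_R(z)$.

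\subsection{Traces of Green potentials}

\begin{lemma}\label{bump}
There are $c,C,K>0$ such that, for all $z\in\partial\Omega$ and all small $r$, there are $\phi\in C_c^\infty(\Omega\cap B_{2Kr}(z))$ and a unit vector $e$ with
\[
|\phi|\le r^{-s},\qquad\cE(G\phi)\le Cr^N,\qquad\int\phi\,\partial_eG\phi\ge cr^n .
\]
\end{lemma}

\begin{proof}
Rescale so that $z=0$ and $r=1$. Then $\Omega$ coincides with an epigraph in a large ball. Fix a cutoff $\varphi\not\equiv0$ supported in $B_{1/(2+2\mu)}$. For $t\ge1$ let
\[
\phi_t:=\varphi(\cdot-te_N),\qquad\Theta(t):=\int\phi_t\,G\phi_t=\cE(G\phi_t).
\]
By \eqref{poincare}, $\Theta\le C(K)$ on $[1,K]$. Let $\Theta_\infty:=\infty$ if $2s\ge N$. If $2s<N$, let $\Theta_\infty:=\cE(I)$, where $I>0$ is the Riesz potential solving $LI=\phi_1$. In this case the Sobolev inequality gives
\[
\Theta_\infty-\Theta(1)=\cE(I-G\phi_1)\ge c\,\|I\|^2_{L^{2N/(N-2s)}(\R^N\setminus\Omega)}\ge c .
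\]
The quantity $\Theta$ increases with the domain, and $\Omega\supset B_{K/(1+\mu)}(Ke_N)$. By \eqref{boggio}, its value for this ball tends to $\Theta_\infty$ as $K\to\infty$. In both cases, $\Theta(K)\ge\Theta(1)+c$ for some fixed $K$. Since $\Theta'(t)=2\int\phi_t\,\partial_NG\phi_t$, the mean value theorem gives the claim.
\end{proof}

\begin{prop}\label{trace}
Let $f\in L^\infty(\Omega)$ and $v=Gf$. There is $a_v\in L^q(\partial\Omega)$ such that, for a.e.\ $z\in\partial\Omega$,
\begin{equation}\label{blowup}
v_{r}(x):=r^{-s}v(z+rx)\longrightarrow a_v(z)\,(-x\cdot\nu(z))_+^s\qquad\text{in $\cL^1_s$ as }r\to0 .
\end{equation}
There is a constant $\kappa=\kappa(N,s)\ne0$ such that, for $v=G\phi$ and $w=G\tilde\phi$ with $\phi,\tilde\phi\in C_c^\infty(\Omega)$, and for $e\in\R^N$,
\begin{equation}\label{ibp}
\int_\Omega\big(\phi\,\partial_ew+\tilde\phi\,\partial_ev\big)\,dx=-\kappa\int_{\partial\Omega}a_v\,a_w\;e\cdot\nu\,dz .
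\end{equation}
\end{prop}

In smooth domains, \eqref{ibp} is the integration by parts formula of Ros-Oton and Serra \cite{RS15}.

\begin{proof}
Assume first that $f=\phi\in C_c^\infty(\Omega)$.

\emph{Step 1: a boundary density.} For $\eta\in C_c^\infty(\R^N)$ let $Q_\eta(w):=\langle\partial_ew,[L,\eta]w\rangle$. The commutator has order $2s-1$, and its kernel vanishes unless one variable lies in $\supp\eta$. Hence $Q_\eta$ is a continuous quadratic form on $\cL^1_s\cap H^s_{loc}(\R^N)$. For $w\in C_c^\infty(\R^N)$,
\[
Q_\eta(w)=-\int Lw\,(2\eta\,\partial_ew+w\,\partial_e\eta).
\]
Let $v^t:=\zeta_tv\in C_c^\infty(\Omega)$ and $R_t:=Lv^t-\phi$. For small $t$, Lemma \ref{comm:lem} gives $|R_t|\le Ct\Lambda_t(\cM_sv)$ in $\Omega$. By \eqref{Lambda} and \eqref{G1},
\[
\cE(v^t-v)=\int_\Omega R_t\,(v^t-v)\le Ct\int_{\partial\Omega}(\cM_sv)^2\to0 .
\]
Therefore
\begin{equation}\label{J}
J(\eta):=Q_\eta(v)+\int\phi\,(2\eta\,\partial_ev+v\,\partial_e\eta)=-\lim_{t\to0}\int R_t\,(2\eta\,\partial_ev^t+v^t\,\partial_e\eta).
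\end{equation}
Let $W:=(|\nabla v|+|v|/d)1_\Omega$, so that $|\nabla v^t|\le CW$. By \eqref{interior}, $\cN_{s-1}W\le C(\phi)(1+\cM_sv)$. By \eqref{NM}, $k:=\cM_sv+\cM_{s-1}W\in L^2(\partial\Omega)$. Since $|\eta(x)|\le|\eta(z)|+C_\eta|x-z|$, \eqref{dyadic} gives $T_{s-1}(\eta W;z,t)\le(|\eta(z)|+C_\eta t)k(z)$. Using \eqref{Lambda} in \eqref{J}, we find
\[
|J(\eta)|\le C\int_{\partial\Omega}|\eta|\,k^2\,dz .
\]
So $J(\eta)=\int_{\partial\Omega}\eta\,\theta_e\,dz$ for some $\theta_e\in L^1(\partial\Omega)$. Take $\eta=1$ near $\overline\Omega$ in the last expression of \eqref{J}. Since $\int Lv^t\,\partial_ev^t=0$, we get
\begin{equation}\label{total}
\int_{\partial\Omega}\theta_e\,dz=2\int\phi\,\partial_ev .
\end{equation}

\emph{Step 2: blow-up.} Let $z$ be a point where $\partial\Omega$ is differentiable and $\cM_sv(z)<\infty$, and which is a Lebesgue point of $\nu$ and of $\theta_{e_1},\dots,\theta_{e_N}$. Then $T_s(v_r;0,R)$ is bounded for $r\le1\le R$. By Lemma \ref{rellich}(ii), $v_r$ is precompact in $\cL^1_s\cap H^s_{loc}$ as $r\to0$. By Lemma \ref{half}(ii), each cluster point has the form $cV$ with $V=(-x\cdot\nu(z))_+^s$.

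Fix a radial $\eta$ whose integral over hyperplanes through $0$ equals $1$. By symmetry, $Q_\eta(V)=-\kappa\,e\cdot\nu(z)$ with $\kappa=\kappa(N,s)$. By scaling,
\[
Q_\eta(v_r)=r^{-n}J\big(\eta(\tfrac{\cdot-z}r)\big)\to\theta_e(z)\qquad\text{as }r\to0 .
\]
Hence $\theta_e(z)=-\kappa c^2\,e\cdot\nu(z)$ for each cluster point $cV$. By \eqref{total} and Lemma \ref{bump}, $\kappa\ne0$. So $c^2$ is the same for all cluster points. The cluster set is connected, because $r\mapsto v_r$ is continuous, and thus it is a single point. This proves \eqref{blowup}. Formula \eqref{ibp} follows from \eqref{total} by polarization.

\emph{Step 3: bounded data.} For $f\in L^\infty(\Omega)$, take $\phi_j\in C_c^\infty(\Omega)$ converging to $f$ boundedly and a.e. By \eqref{G1}, $\cM_sG(f-\phi_j)\to0$ in $L^q$. Since $\|v_r\|_{\cL^1_s}=T_s(v;z,r)$, \eqref{blowup} passes to the limit, and $|a_v|\le C\cM_sv$.
\end{proof}

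\begin{proof}[Proof of Theorem \ref{green:thm}]
The estimate follows from \eqref{G1} and \eqref{NM}. By \eqref{interior}, the convergence in \eqref{blowup} is locally uniform in the open half-space. So $v/d^s\to a_v$ nontangentially a.e.

Let $E_x$ be a fundamental solution of $L$ with pole $x\in\Omega$, multiplied by a cutoff in $C_c^\infty(\Omega)$ that equals $1$ near $x$. Then $LE_x=\delta_x-f_x$ with $f_x$ bounded, and $G_s(x,\cdot)=E_x+Gf_x$. Hence
\begin{equation}\label{martin}
M_s(x,\cdot)=a_{Gf_x}\in L^q(\partial\Omega).\qedhere
\end{equation}
\end{proof}

Since $M_s$ may change sign, the following lemma replaces Hopf's lemma.

\begin{lemma}\label{hopf}
If $Z\subset\partial\Omega$ is measurable and $a_{G\phi}=0$ a.e.\ in $Z$ for every $\phi\in C_c^\infty(\Omega)$, then $Z$ is a null set.
\end{lemma}

\begin{proof}
Let $z\in\partial\Omega$, let $\phi$ be given by Lemma \ref{bump}, and let $v=G\phi$. By \eqref{ibp}, $\int_{\partial\Omega}a_v^2\ge cr^n$. By \eqref{poincare} and \eqref{dyadic}, $T_s(v;y,R)\le C(r/R)^{N/2}$ for all $y\in\partial\Omega$ and $R>0$. Theorem \ref{local:thm}, rescaled, gives
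\[
\int_{\Sigma_{2R}(z)\setminus\Sigma_R(z)}a_v^2\le Cr^n\,\frac rR\quad\text{for }R\ge4Kr,\qquad\int_{\Sigma_{K'r}(z)}|a_v|^q\le C(K')\,r^n .
\]
For a large fixed $K'$, the first bound shows that $\int_{\Sigma_{K'r}(z)}a_v^2\ge cr^n/2$. By the second bound and H\"older's inequality, $|\Sigma_{K'r}(z)\setminus Z|\ge c'r^n$. So $Z$ has no density point.
\end{proof}

\subsection{Proof of Theorem \ref{main:thm}}

Let $p$ be admissible.

\emph{Step 1: the Martin operator.} Let $g\in L^p(\partial\Omega)$ and $u_t:=G\Lambda_tg$. As $t\to0$, $Lu_t\to0$ locally uniformly in $\Omega$. By \eqref{G2}, $\int_{\{d<r\}}|u_t|\le Cr^s\|g\|_{L^p}$. Together with \eqref{interior}, this shows that $u_t$ is precompact in $L^1$. For $f\in L^\infty(\Omega)$, \eqref{blowup}, \eqref{G1}, and dominated convergence give
\[
\int_\Omega u_tf=\int_\Omega Gf\,\Lambda_tg\longrightarrow c_0\int_{\partial\Omega}g\,a_{Gf},\qquad c_0:=\int_{\R^N}\frac{(x_N)_+^s\,dx}{(1+|x|)^{N+2s}} .
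\]
Hence $\cP g:=\frac\kappa{sc_0}\lim_{t\to0}u_t$ exists in $L^1$. It is $s$-harmonic in $\Omega$ and vanishes outside. By \eqref{G2}, Fatou's lemma, and \eqref{NM},
\begin{equation}\label{P}
\int_\Omega f\,\cP g=\frac\kappa s\int_{\partial\Omega}g\,a_{Gf},\qquad\|\cN_{s-1}\cP g\|_{L^p}\le C\|g\|_{L^p}.
\end{equation}

\emph{Step 2: boundary values.} For this step we may assume that $p\le2$. Let $X$ be the set of all $g\in L^p(\partial\Omega)$ such that $\cP g/d^{s-1}\to g$ nontangentially a.e. By \eqref{P}, $X$ is a closed subspace. We show that $X=L^p$.

If $g=0$ near a point $z$, then $Lu_t$ is bounded near $z$, uniformly in $t$. By Theorem \ref{local:thm} and Fatou's lemma, $\cM_s\cP g<\infty$ a.e.\ near $z$, so $\cP g/d^{s-1}\to0$ there. It follows that $X$ is stable under multiplication by the indicator function of any surface ball whose relative boundary is a null set.

Next let $v=G\phi$ with $\phi\in C_c^\infty(\Omega)$, and let $g=-s\,a_v\,e\cdot\nu$. By \eqref{ibp} and \eqref{P},
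\[
\partial_ev=G(\partial_e\phi)+\cP g\qquad\text{in }\Omega .
\]
By \eqref{blowup} and \eqref{interior}, $\partial_ev/d^{s-1}\to g$ nontangentially a.e. By Theorem \ref{green:thm}, $G(\partial_e\phi)/d^{s-1}\to0$. Thus $g\in X$.

Consequently, if $k\in L^{p'}$ annihilates $X$, then $k\,a_{G\phi}=0$ a.e.\ for every $\phi\in C_c^\infty(\Omega)$. By Lemma \ref{hopf}, $k=0$. So $X=L^p$.

\emph{Step 3: every solution is of this form.} Let $u$ be $s$-harmonic in $\Omega$, vanish outside, and satisfy $\cN_{s-1}u\in L^p$. By \eqref{NM}, $\cM_{s-1}u\in L^p$. Let $w=G\phi$ with $\phi\in C_c^\infty(\Omega)$. By Lemma \ref{comm:lem} and \eqref{Lambda},
\[
\Big|\int\zeta_tu\,\phi\Big|=\Big|\int_\Omega L(\zeta_tu)\,w\Big|\le C\int_{\partial\Omega}\cM_{s-1}u\;T_s(w;\cdot,t).
\]
Letting $t\to0$ and using \eqref{blowup}, we get $|\int u\phi|\le C\int_{\partial\Omega}\cM_{s-1}u\,|a_w|$. By the Hahn--Banach theorem, there is $g$ with $|g|\le C\cM_{s-1}u$ and $\int u\phi=\frac\kappa s\int g\,a_{G\phi}$ for all $\phi$. Hence $u=\cP g$, and $g$ is the trace of $u$ by Step 2.

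\emph{Step 4: conclusion.} The function $Lh$ is bounded in $\Omega$. By \eqref{G2}, \eqref{NM}, Theorem \ref{green:thm}, and Steps 1 and 2,
\[
u=h+G(f-Lh)+\cP g
\]
is an $L^p$-solution satisfying \eqref{main:est}. Uniqueness and the last statement of the theorem follow from Step 3.

By Fubini's theorem, $-G(Lh)=\int\Gamma_s(\cdot,y)h(y)\,dy$. Testing $L\cP g=0$ with mollifications of $E_x$ gives $\cP g(x)=\int f_x\,\cP g$. By \eqref{P} and \eqref{martin},
\[
\cP g(x)=\frac\kappa s\int_{\partial\Omega}M_s(x,z)g(z)\,dz .
\]
To compute $\kappa$, let $\Omega=B_1$ and $u=(1-|x|^2)_+^{s-1}$. This function is $s$-harmonic \cite{AJS} and has trace $2^{s-1}$. By \eqref{boggio}, $M_s(0,\cdot)=2^sk_{N,s}/s$. Hence $1=u(0)=\kappa/\Gamma(s+1)^2$, and \eqref{rep} follows. \qed

\section{Counterexamples}\label{sec:ex}

By the uniqueness of $L^2$-solutions and by \eqref{NM}, Theorem \ref{sharp:thm}(i) follows once we find $\Omega$ and $f\in L^\infty(\Omega)$ with $\cM_{s-1}G_\Omega f\notin L^p(\partial\Omega)$. We may assume that $p<\infty$. The same examples prove the negative part of Corollary \ref{AM}. Its positive part is Theorem \ref{main:thm} with $p=\infty$.

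\subsection{One thin cone}

\begin{proof}[Proof of Theorem \ref{sharp:thm} for $2s\ge n$]
Let $\gamma_0:=s-\frac n2$. Let $\mathcal C_\eps$ be the cone over $\{\theta\in S^n:|\theta+e_N|>\eps\}$. We first construct homogeneous solutions in $\mathcal C_\eps$ whose degrees tend to $\gamma_0$.

Equip the complex space $H^s(S^n)$ with the norm given by $\sum_\ell(1+\ell)^{2s}\|\varphi_\ell\|_{L^2}^2$, where $\varphi_\ell$ is the component of degree $\ell$. Let $\cK(\gamma)$ multiply $\varphi_\ell$ by $(1+\ell)^{-2s}\lambda_\ell(\gamma)-1$. By Stirling's formula, $\cK$ is a holomorphic family of compact operators in the strip $-N<\Re\gamma<2s$. Let $\Pi_\eps$ be the orthogonal projection onto the closure of $C_c^\infty(\mathcal C_\eps\cap S^n)$, for $\eps\ge0$, and set
\[
\mathcal A_\eps(\gamma):=I+\Pi_\eps\cK(\gamma)\Pi_\eps .
\]
By \eqref{mellin}, if $\mathcal A_\eps(\gamma)\varphi=0$, then $|x|^\gamma\varphi(x/|x|)$ is $s$-harmonic in $\mathcal C_\eps$ and vanishes outside.

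Let $\varphi_0(\theta):=|\theta+e_N|^{2s-n}$. It lies in the range of $\Pi_0$. Indeed, if $2s>n$, cutting it off at distance $\eps$ from $-e_N$ changes it by $O(\eps^{s-n/2})$ in $H^s$. If $2s=n$, points have zero $H^s$ capacity. By the Funk--Hecke formula, the kernel $|\theta-\theta'|^{2s-n}$ acts on harmonics of degree $\ell$ as multiplication by
\[
4^s\pi^{n/2}\,\frac{\Gamma(s)}{\Gamma(\frac n2-s)}\,\frac{\Gamma(\ell+\frac n2-s)}{\Gamma(\ell+\frac n2+s)},\qquad\text{whereas}\qquad\lambda_\ell(\gamma_0)=\frac{\Gamma(\ell+\frac n2+s)}{\Gamma(\ell+\frac n2-s)}
\]
by the duplication formula. Both expressions are understood by continuity in $s$. Their product does not depend on $\ell$, so the multiplier $\lambda_\ell(\gamma_0)$ maps $\varphi_0$ to a multiple of $\delta_{-e_N}$. Hence $\mathcal A_0(\gamma_0)\varphi_0=0$.

At $\gamma=s-\frac N2+i$ all $\lambda_\ell(\gamma)$ are positive, so $\mathcal A_0(\gamma)$ is invertible there. By the analytic Fredholm theorem, $\mathcal A_0$ is invertible on every small circle around $\gamma_0$. Since $\Pi_\eps\to\Pi_0$ strongly, $\mathcal A_\eps\to\mathcal A_0$ in norm, locally uniformly in $\gamma$. So $\mathcal A_\eps^{-1}$ is bounded on such a circle for small $\eps$. If $\mathcal A_\eps$ were invertible in the whole disc along a sequence $\eps\to0$, the maximum modulus principle would bound $\mathcal A_\eps(\gamma_0)^{-1}$. This contradicts $\mathcal A_0(\gamma_0)\varphi_0=0$. Thus, for small $\eps$, there are $\gamma=\gamma_\eps\to\gamma_0$ and $\varphi\ne0$ with $\mathcal A_\eps(\gamma)\varphi=0$.

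Let $\gamma^*:=2s-N-\gamma$. Since $\lambda_\ell(\gamma^*)=\lambda_\ell(\gamma)$, both $v:=|x|^\gamma\varphi$ and $v^*:=|x|^{\gamma^*}\varphi$ are $s$-harmonic in $\mathcal C_\eps$. Away from the vertex they belong to $d^sC^\infty$, by the following results of \cite[Theorems 4.2 and 4.4]{G15}. In a smooth domain, a function $w\in\cH^s_0$ with $Lw\in H^{t-2s}$ belongs to the transmission space $H^{s(t)}$. For a cutoff $\chi$, the operators $L$ and $[L,\chi]$ map this space to $H^{t-2s}$ and $H^{t-2s+1}$, respectively. The intersection of all these spaces is $d^sC^\infty$. The claim follows by induction on $t$ with nested cutoffs.

Let $\Omega$ be a bounded domain that coincides with $\mathcal C_\eps$ in $B_2$ and is smooth away from $0$. Let $\chi\in C_c^\infty(B_1)$ equal $1$ near $0$. By the preceding paragraph, $L(\chi v)$ and $L(\chi v^*)$ are bounded in $\Omega$.

(i) Since $\Re\gamma>s-\frac N2$ for small $\eps$, we have $\chi v\in\cH^s_0(\Omega)$. So $\chi v=G_\Omega f$ with $f$ bounded. Near $0$, $\cM_{s-1}(\chi v)(z)\ge c|z|^{\Re\gamma-s+1}$. The exponent tends to $1-\frac n2$ as $\eps\to0$. Given $p>p_*=\frac{2n}{n-2}$, this function is not in $L^p(\partial\Omega)$ if $\eps$ is small.

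(ii) We have $|v^*|\le C|x|^{\Re\gamma^*-s}d^s$ in $B_1$. So $\chi v^*$ has zero trace, and $\cN_{s-1}(\chi v^*)(z)\le C|z|^{\Re\gamma^*-s+1}$. The exponent tends to $-\frac n2$. Given $p<2$, this function is in $L^p$ for small $\eps$. Therefore $u=\chi v^*-G_\Omega L(\chi v^*)$ is an $L^p$-solution with zero data. It is nonzero by \eqref{G1}, because $\cM_s(\chi v^*)(z)\ge c|z|^{\Re\gamma^*-s}$ is not in $L^2$.

In both cases, the real or the imaginary part gives a real-valued example.
\end{proof}

\subsection{A Cantor set of cones}

\begin{proof}[Proof of Theorem \ref{sharp:thm}(i) for $2<2s<n$]
Since $p>\frac{2s}{s-1}$, there are $k\in(0,n-2s)$ and $\alpha>0$ with $p(s-1-\alpha)>n-k$. Let $E\ni0$ be a compact Ahlfors $k$-regular subset of the unit ball of $\R^n$, which we identify with $E\times\{0\}$. For small $\eps>0$ let
\[
\Omega_0:=\{|x'|<2,\ -1<x_N<2\},\qquad\Omega_\eps:=\{x\in\Omega_0:\ \eps x_N>-\dist(x',E)\}.
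\]
These are Lipschitz domains. Let $\xi_\eps(x')$ be a cutoff at scale $\eps$ that equals $1$ on $\{\dist(\cdot,E)\le3\eps\}$ and vanishes on $\{\dist(\cdot,E)\ge4\eps\}$. By Ahlfors regularity and interpolation between integer orders,
\begin{equation}\label{cap}
\|\varphi\,\xi_\eps\|_{H^s}^2\le C(\varphi)\,\eps^{n-k-2s}\to0\qquad\text{for }\varphi\in C_c^\infty(\R^N).
\end{equation}
This holds uniformly when $E$ is replaced by $(E-z)/r$ with $z\in E$ and $r\le1$.

\emph{Claim.} There is $C_0\ge1$ such that the following holds for all $\eta,\delta\in(0,\frac12]$ and $\eps\le\eps_0(\eta,\delta)$. Let $z\in E$, $r\le\frac14$, and $v\in\cH^s_0(\Omega_\eps)$, with $Lv=0$ in $\Omega_\eps\cap B_{2r}(z)$ and $T(v-1;z,r)\le\delta$. Then there is $c\in\R$ with
\[
|c-1|\le C_0\delta,\qquad T(v-c;z,\eta r)\le C_0\delta\eta .
\]

To prove it, take such functions $v_j$ with $\eps_j\to0$, rescaled so that $z=0$ and $r=1$. By Lemma \ref{rellich}(i), whose constant does not depend on the Lipschitz constant, they are bounded in $H^s_{loc}(B_2)$. For $\varphi\in C_c^\infty(B_1)$, \eqref{cap} gives $\langle Lv_j,\varphi\rangle=\langle Lv_j,\varphi\,\xi_{\eps_j}\rangle\to0$. Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_{3/2}$. Along a subsequence, $\chi(v_j-1)\to w$ in $L^1$, where $\|w\|_{L^1}\le C\delta$ and $|Lw|\le C\delta$ in all of $B_1$. By \eqref{interior}, $\|w\|_{C^1(B_{1/2})}\le C\delta$. With $c=1+w(0)$ we get
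\[
\limsup_{j\to\infty} T(v_j-c;0,\eta)\le C\delta(\eta+\eta^{2s}),
\]
and the claim follows.

Fix $\eta:=1/(2C_0)$. Then fix $\delta\le\frac12T(1;0,1)$ so small that $1-C_0\delta\ge\max\{\frac12,\eta^\alpha\}$. The Green function of $\Omega_0$ has a pole at $0$, so there is $\phi\in C_c^\infty(\Omega_0\cap\{x_N>0\})$ with $G_{\Omega_0}\phi(0)=1$. By \eqref{cap}, $\bigcup_\eps\cH^s_0(\Omega_\eps)$ is dense in $\cH^s_0(\Omega_0)$. Hence $v:=G_{\Omega_\eps}\phi\to G_{\Omega_0}\phi$ in $H^s$ as $\eps\to0$.

We can therefore choose first $r_0$ and then $\eps$ so small that $\phi=0$ in $B_{3r_0}$ and $T(v-1;z,r_0)\le\delta$ for all $z\in E\cap B_{r_0}$. In the situation of the claim, $T(v/c-1;z,\eta r)\le\delta$ and $c\ge\eta^\alpha$. By iteration, $T(v;z,r)\ge c_1r^\alpha$ for these $z$ and all $r\le r_0$.

Thus $\cM_{s-1}v\ge c_2r^{\alpha-s+1}$ on at least $c_2r^{-k}$ disjoint surface balls of radius $r$. It follows that
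\[
\int_{\partial\Omega_\eps}(\cM_{s-1}v)^p\,dz\ge c_3\,r^{\,n-k-p(s-1-\alpha)}\to\infty\qquad\text{as }r\to0 .\qedhere
\]
\end{proof}

\appendix

\section{Boundedness of local solutions}

We follow Maz'ya's method of weighted positivity \cite{M99}. For $s<1$ and for $N\le2s+2$, the weighted positivity of $(-\Delta)^s$ is due to Eilertsen \cite{E00}. We include a proof that also covers the other orders in dimensions $N\le7$.

\begin{lemma}\label{weighted}
Under \eqref{Hb}, every real $w\in C_c^\infty(\R^N)$ satisfies $w(0)^2\le C\int_{\R^N}w\,Lw\,|x|^{2s-N}dx$.
\end{lemma}

\begin{proof}
We first show that $\Re\lambda_\ell(2iy)\ge0$ for $y>0$. Let $A(t):=\operatorname{Im}\log\Gamma(t+iy)$ for $t\ge0$. Then $A'(t)=\sum_{j\ge0}\frac y{(t+j)^2+y^2}$, so $A$ is increasing and concave. Also $A(t+1)-A(t)=\arg(t+iy)\le\frac\pi2$. With $t=\frac\ell2$ and $s'=\frac N2-s$, \eqref{mellin} gives
\[
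-\arg\lambda_\ell(2iy)=\vartheta:=A(t+s)+A(t+s')-A(t)-A(t+s+s')\ge0 .
\]
We need $\vartheta\le\frac\pi2$. If $\min\{s,s'\}\le1$, then $\vartheta\le A(t+1)-A(t)\le\frac\pi2$.

Let now $s+s'\le\frac72$. By concavity, $\vartheta$ increases with $s$ and $s'$, and for a given sum it is largest when $s=s'$. Hence $\vartheta\le A(t+1)-A(t)-I$, where
\[
I:=A(t+1)+A(t+\tfrac72)-2A(t+\tfrac74)=\int_1^\infty\frac{y\,m(u)\,du}{(t+u)^2+y^2},\qquad m(u):=\sum_{j\ge0}\big(1_{(\frac74,\frac72)}-1_{(1,\frac74)}\big)(u-j).
\]
We have $m\le0$ on $(1,\frac74)$ and $m\ge0$ on $(\frac74,\infty)$. The function $\omega(u):=\frac{u^2}{(t+u)^2+y^2}$ is increasing. With $\Psi=\Gamma'/\Gamma$, it follows that
\[
\frac I{y\,\omega(\frac74)}\ge\int_1^\infty\frac{m(u)}{u^2}\,du=\Psi(1)+\Psi(\tfrac72)-2\Psi(\tfrac74)=4\log2+\tfrac25-\pi>0 .
\]
So $\vartheta\le\frac\pi2$ in this case too.

Let $\tilde w_\ell(\gamma):=\int_0^\infty r^{-\gamma-1}w_\ell(r\,\cdot)\,dr$, where $w_\ell$ is the component of $w$ of degree $\ell$. For small $\eps>0$, Plancherel's theorem gives
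\[
\int w\,Lw\,|x|^{2s-N+2\eps}dx=\frac1{2\pi}\sum_\ell\int_\R\Re\lambda_\ell(-\eps+i\tau)\,\|\tilde w_\ell(-\eps+i\tau)\|^2_{L^2(S^n)}\,d\tau .
\]
The functions $\tilde w_\ell$ extend holomorphically to $\Re\gamma<1$, except for the pole $-w(0)/\gamma$ of $\tilde w_0$. They decay rapidly in $\ell$ and $\tau$. Moreover, $\lambda_0(\gamma)=-c\gamma+O(|\gamma|^2)$ with $c>0$. As $\eps\to0$, the right side tends to $\frac c2\omega_Nw(0)^2$ plus the same expression with $\eps=0$. The latter is nonnegative by the first part.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bounded}]
Let $[v]\le1$ and $w:=\chi v$, where $\chi\in C_c^\infty(B_2)$ equals $1$ on $B_{7/4}$. Then $\|w\|_{H^s}\le C$ by Lemma \ref{rellich}(i), and $|Lw|\le C$ in $D\cap B_{5/3}$.

Fix $y\in D\cap B_{5/4}$. Approximate $w$ in $H^s$ by functions $w_j\in C_c^\infty(D\cap B_2)$ that are mollifications of $w$ near $y$. Near $y$, $w_j\to w$ uniformly and $Lw_j\to Lw$ boundedly a.e. So Lemma \ref{weighted}, centered at $y$, passes to the limit. We split the resulting pairing with a cutoff in $C_c^\infty(B_{5/3})$ that equals $1$ on $B_{3/2}$. The outer part is at most $C\|w\|_{H^s}^2$. Hence
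\[
w(y)^2\le C+C\int_{B_2}\frac{|w(x)|}{|x-y|^{N-2s}}\,dx\qquad\text{for a.e.\ }y\in B_{5/4}.
\]
We start from $w\in L^2$ and apply Young's inequality on a finite sequence of shrinking balls. Each step lowers the reciprocal of the integrability exponent by at least $s/N$, until $\|w\|_{L^\infty(B_1)}\le C$.
\end{proof}

\end{document}
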